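\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\mO}{\mathcal O}
\newcommand{\mE}{\mathcal E}
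\newcommand{\mG}{\mathcal G}
\newcommand{\mI}{\mathcal I}
\newcommand{\mK}{\mathcal K}
\newcommand{\mM}{\mathcal M}
\newcommand{\mP}{\mathcal P}
\newcommand{\mZ}{\mathcal Z}

\begin{document}

\title{An Upper Bound Theorem for Tropicalizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the tropicalization of a smooth $d$-dimensional subvariety of an algebraic torus with Euler characteristic $e\neq 0$ is a union of at most $\binom{3d}{d}|e|$ convex polyhedra. This holds over the Puiseux series, and the bound depends neither on the degree nor on the codimension. The constant cannot be replaced by anything smaller than $3^d$. For an arbitrary subvariety with finite stabilizer we bound the number of polyhedra by the second logarithmic plurigenus, and for schön subvarieties we bound the number of faces of each dimension by a finite difference of plurigenera. These last two bounds are sharp in every dimension. As an application, the number of vertices of a full-dimensional Newton polytope is bounded linearly by the Euler characteristic of the hypersurface, without any genericity assumption on the coefficients.
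\end{abstract}

\section{Introduction}

How much does the tropicalization of a subvariety $Z$ of an algebraic torus know about the topology of $Z$? It does not determine the $\chi_y$-genus, or even its value at $y=1$, which is the Euler characteristic $e(Z)$. For instance, a twisted cubic and a smooth plane cubic in general position in $\mathbb P^3$ have the same tropicalization. Gross \cite{Gro17} responds to this by attaching to a schön subvariety a refined tropicalization, which has the same support and does determine the $\chi_y$-genus. We ask what relation there is between the $\chi_y$-genus and that support itself. Our answer is that the single number $e(Z)$ bounds the size of $\Trop(Z)$, and that it does so linearly.

Bounds of this kind are familiar in three situations. If $Z$ is a smooth curve of genus $g$ with $r$ punctures and $e(Z)<0$, then $\Trop(Z)$ is the image of the dual graph of the stable reduction. The number of edges and legs of this graph is at most
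\begin{equation*}
3g-3+2r\leq 3\,|e(Z)| \ .
\end{equation*}
If $Z$ is a generic hypersurface, then $|e(Z)|$ is the normalized volume of its Newton polytope \cite{Kou76}, and $\Trop(Z)$ is dual to a lattice subdivision of that polytope. Finally, if $Z$ is the complement of $r$ hyperplanes in general position in $\mathbb P^d$, then Speyer's $f$-vector conjecture \cite{Spe08}, which he proved for linear spaces realizable in characteristic $0$ \cite{Spe09}, bounds the number of facets of $\Trop(Z)$ by $\binom{2r-d-2}{d}$.

Each of these results rests on a combinatorial model of the tropicalization: a graph, a lattice subdivision, or a matroid subdivision. A general subvariety has no such model, and its tropicalization need not even have a coarsest polyhedral structure \cite{ST08}. What the three cases have in common is that the largest possible number of facets is the dimension of a space of forms. If $D$ is the boundary of a simple normal crossings compactification $X$ of $Z$, then in all three cases this number is the case $m=2$ of the logarithmic plurigenus
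\begin{equation*}
P_m(Z)=h^0\big(X,m(K_X+D)\big) \ ,
\end{equation*}
provided, for hypersurfaces, that the polytope has a regular unimodular triangulation. We will see that $P_2(Z)$ is an upper bound in general. The following theorem collects our results. The ground field is the field $K$ of algebraic Puiseux series, so varieties over $\C$ are included; for arbitrary Puiseux series see Remark \ref{rem:puiseux}.

\begin{thm}
\label{thm:main}
Let $Z$ be a subvariety of dimension $d\geq 1$ of an algebraic torus over $K$, and assume that its stabilizer is finite. Then $\Trop(Z)$ is the union of a finite set $\mP$ of $d$-dimensional convex rational polyhedra with the following properties.
\begin{enumerate}[label=(\roman*)]
\item We have $|\mP|\leq P_2(Z)$.
\item If $Z$ is schön, then the total number $f^j$ of distinct faces of codimension $j$ of the polyhedra in $\mP$ satisfies
\begin{equation*}
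f^j\leq \sum_{i=0}^j(-1)^{j-i}\binom ji P_{i+2}(Z)\leq P_{j+2}(Z) \ .
\end{equation*}
\item If $Z$ is smooth, then $P_m(Z)\leq\binom{md+d}{d}|e(Z)|$ for all $m\geq1$. In particular,
\begin{equation*}
|\mP|\leq \binom{3d}{d}\,|e(Z)| \ ,
\end{equation*}
and if $Z$ is schön, then $f^j\leq\binom{(j+3)d}{d}|e(Z)|$ for all $j$.
\end{enumerate}
For smooth $Z$, the stabilizer is finite if and only if $e(Z)\neq 0$.
\end{thm}

The polyhedra in $\mP$ are the higher-dimensional counterparts of the edges of the stable graph. Like the images of those edges, they may cross or overlap. The bound in (i) and the first bound in (ii) are attained by every smooth tropical hypersurface (Example \ref{ex:hypersurface}). The best constant that could replace $\binom{3d}d\leq (27/4)^d$ in (iii) is at least $3^d$ (Example \ref{ex:pants}). So its growth is exponential, but we do not determine it for $d>1$. By Huh's theorem \cite{Huh13}, part (iii) is also a lower bound for the maximum likelihood degree of $Z$ that can be read off from the set $\Trop(Z)$.

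To prove (i) and (ii) we spread $Z$ out over a curve and pass to the log canonical model. The idea of relating tropicalizations to log canonical models goes back to Tevelev \cite{Tev07} and to Hacking, Keel, and Tevelev \cite{HKT09}. We show that, however singular $Z$ may be, this model is formally toric at finitely many distinguished points, and that the cones at these points cover the tropicalization. A vanishing theorem of the type found by Ambro and Fujino \cite{Fuj11} then shows that bicanonical forms separate these points.

The inequality for $P_m(Z)$ in (iii) is a quantitative form of the theorem of Popa and Schnell \cite{PS14} that one-forms on varieties of general type have zeros, in the logarithmic version due to Wei \cite{Wei20}; see also \cite{Vil21}. Our proof uses the Koszul complex of a one-form as in the work of Zhang \cite{Zha97}, together with a comparison of two complexes in the manner of Viehweg and Zuo \cite{VZ01}. We apply these after blowing up the zeros of the form.

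We prove (iii) in Section \ref{sec:euler}, and (i) and (ii) in Section \ref{sec:cells}. There we also deduce that every Laurent polynomial $f$ in $n$ variables with $n$-dimensional Newton polytope satisfies
\begin{equation*}
\#\{\text{vertices of the Newton polytope of }f\}\leq\binom{3n}{n}\,|e(V(f))| \ .
\end{equation*}
Here $V(f)$ may be reducible and arbitrarily singular.

\section{Preliminaries}

We fix notation and state the results that we use. Let $K$ be the algebraic closure of $\C(t)$ in the field of Puiseux series. Varieties are integral and subvarieties are closed. Throughout, $T$ is a torus with character lattice $M$ and cocharacter lattice $N$, and $Z\subseteq T$ is a subvariety over $K$ of dimension $d\geq1$. We write $x^u$ for the character given by $u\in M$, and snc for simple normal crossings.

\subsection*{Tropicalizations}

The tropicalization $\Trop(Z)\subseteq N_\R$ is the set of linear forms $u\mapsto v(x^u)$, where $v\colon K[Z]\to\R\cup\{\infty\}$ runs through the semivaluations extending the valuation of $K$. It can be computed over any subfield over which $Z$ is defined, and it is the support of a rational polyhedral complex of pure dimension $d$ \cite{MS15}.

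We call $w\in\Trop(Z)$ \emph{generic} if $1$ and the numbers $\langle u,w\rangle$ span a $\Q$-vector space of dimension $d+1$. Generic points are dense in $\Trop(Z)$. Functions with rationally independent values are algebraically independent over $\C$. Hence a semivaluation inducing a generic point has trivial kernel, so it is a valuation of the function field.

\subsection*{Logarithmic plurigenera}

Let $X$ be a smooth projective variety with an snc divisor $D$ and a proper birational morphism $X\setminus D\to Z$. The numbers $P_m(Z)=h^0(X,m(K_X+D))$ depend only on $Z$. If the stabilizer of $Z$ in $T$ is finite, then $K_X+D$ is big \cite{Iit76,Abr94}. If $X\setminus D=Z$, then the logarithmic Gauss--Bonnet formula says that $\deg c_d(\Omega^1_X(\log D))=(-1)^de(Z)$.

\subsection*{Models and schön subvarieties}

The variety $Z$ is defined over the function field of a smooth affine complex curve $B$, on which the valuation of $K$ singles out a point $o$. After shrinking $B$, rescaling the valuation, and renaming, we may assume that $t\in\mO(B)$ has divisor $o$ and valuation $1$. This changes $\Trop(Z)$ only by a dilation. Let $\mZ$ be the closure of $Z$ in $T\times(B\setminus o)$.

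An \emph{snc model} is a smooth variety $X$, projective over $B$, with an snc divisor $D$ and a proper birational morphism $X\setminus D\to\mZ$ over $B$. In particular, $D$ contains the fiber over $o$. The ring $\bigoplus_m H^0(X,m(K_X+D))$ is the same for all snc models over $B$. Its piece of degree $m$ is a projective $\mO(B)$-module of rank $P_m(Z)$.

The variety $Z$ is \emph{schön} if all its initial degenerations are smooth. It is then smooth itself. After a finite base change and after shrinking $B$, the closure of $\mZ$ in a suitable toric scheme is an snc model that meets all orbits transversally \cite{HK12,LQ11}. Its logarithmic cotangent bundle is a quotient of the trivial bundle spanned by $\dlog t$ and the forms $\dlog x^u$. All we need is the consequence that \emph{a schön subvariety has an snc model for which $K_X+D$ is globally generated}. For schön $Z$ we always choose $B$ so that such a model exists.

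\subsection*{Log canonical centers}

Let $Y$ be a normal variety and $\Delta$ a reduced divisor such that $K_Y+\Delta$ is $\Q$-Cartier. For a resolution $q\colon W\to Y$ write
\begin{equation}
\label{eq:crepant}
K_W+\Xi=q^*(K_Y+\Delta)\ ,\qquad \Xi=\sum_F\xi_FF \ .
\end{equation}
The pair is \emph{log canonical} if always $\xi_F\leq 1$. The divisors $F$ with $\xi_F=1$ are then its \emph{lc places}, and their images are its \emph{lc centers}. There are finitely many lc centers, and an intersection of lc centers is a union of lc centers \cite[Thm.\ 9.1]{Fuj11}. The lc centers of an snc pair are the strata of its boundary.

\subsection*{Vanishing theorems}

We need the following two statements, both in characteristic $0$.
\begin{enumerate}[label=(V\arabic*)]
\item Let $g\colon W\to V$ be a projective morphism from a smooth variety, and let $A$ be a $g$-nef and $g$-big $\Q$-divisor whose fractional part has snc support. Then $R^ig_*\mO_W(K_W+\lceil A\rceil)=0$ for $i>0$. This is the Kawamata--Viehweg theorem \cite[Thm.\ 1-2-3]{KMM87}.
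\item Let $D$ be an snc divisor on a smooth projective variety $X$, and let $A$ be an ample $\Q$-divisor whose fractional part is supported on $D$. Then
\begin{equation*}
H^i\big(X,\Omega^j_X(\log D)(-\lceil A\rceil)\big)=0\qquad\text{for } i+j<\dim X \ .
\end{equation*}
This follows from the work of Esnault and Viehweg \cite[Thm.\ 6.2]{EV92}. It is the Serre dual of the case $G=D$ of \cite[Thm.\ 2.1.1]{AMPW}.
\end{enumerate}

\section{Plurigenera and the Euler characteristic}
\label{sec:euler}

The valuation plays no role in this section, and all varieties are over $K$. We begin with an obstruction to bigness. It is stated for subsheaves of the logarithmic cotangent bundle, because that is where a one-form lives once its zeros have been divided out.

\begin{prop}
\label{prop:notbig}
Let $D$ be an snc divisor on a smooth projective variety $X$ of dimension $d$. Let $\mE\subseteq\Omega^1_X(\log D)$ be a locally free subsheaf of rank $d$, and suppose that $\mE$ has a section $\alpha$ which vanishes nowhere as a section of $\mE$. Then $\det\mE$ is not big.
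\end{prop}

\begin{proof}
Write $\det\mE=\mO_X(L)$ and suppose that $L$ is big. The hypotheses are preserved if we enlarge $D$, and if we pull $\mE$ back along a birational morphism for which the preimage of $D$ is an snc divisor. By Kodaira's lemma and resolution of singularities, we may therefore assume that $L=A+F$, where $A$ is an ample $\Q$-divisor and $F$ is an effective $\Q$-divisor supported on $D$. Then $\lceil A\rceil=L-\lfloor F\rfloor\leq L$.

Consider the complexes with terms
\begin{equation*}
\mK^j=\Big(\bigwedge\nolimits^j\mE\Big)(-L)\qquad\text{and}\qquad \widetilde\mK^j=\Omega^j_X(\log D)(-\lceil A\rceil)
\end{equation*}
in degrees $0\leq j\leq d$, and with differential $\alpha\wedge-$. The first is a subcomplex of the second, so there is a commutative diagram
\begin{equation*}
\begin{array}{ccc}
H^0(X,\mK^d)&\longrightarrow&H^0(X,\widetilde\mK^d)\\
\downarrow&&\downarrow\\
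\mathbb H^d(X,\mK^\bullet)&\longrightarrow&\mathbb H^d(X,\widetilde\mK^\bullet)\ .
\end{array}
\end{equation*}
The top map is injective, and its source is nonzero because $\mK^d=\mO_X$. The kernel of the right-hand map is the image of $\mathbb H^{d-1}$ of the truncated complex $\widetilde\mK^0\to\dots\to\widetilde\mK^{d-1}$. This group is zero, since $H^{d-1-j}(X,\widetilde\mK^j)=0$ for all $j$ by (V2). So the composite through the upper right corner is nonzero. But $\mK^\bullet$ is a twist of the Koszul complex of a nowhere vanishing section, so it is exact and the lower left corner vanishes. This is a contradiction.
\end{proof}

The next proposition gives the inequality for the plurigenera in part (iii) of Theorem \ref{thm:main}, as well as the last sentence of the theorem.

\begin{prop}
\label{prop:plurigenera}
Let $Z$ be smooth. Then the stabilizer of $Z$ is finite if and only if $e(Z)\neq0$. In that case we have
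\begin{equation*}
P_m(Z)\leq\binom{md+d}{d}\,|e(Z)|\qquad\text{for all } m\geq 1\ .
\end{equation*}
\end{prop}

\begin{proof}
If the stabilizer is infinite, then $Z\cong Z'\times\G_m$ and $e(Z)=0$. So assume that it is finite. Let $X$ be a smooth projective compactification of $Z$ with snc boundary $D$. Then $L=K_X+D$ is big.

Let $\alpha$ be a general $K$-linear combination of the forms $\dlog x^u$, with $u$ in a basis of $M$. We recall from \cite{Huh13} how its zeros look. Since $Z$ is closed in $T$, along every component of $D$ some character has a zero or a pole. So $\alpha$ has a nonzero constant residue along every component, and as a section of $\Omega^1_X(\log D)$ it has no zeros on $D$. On $Z$ the forms $\dlog x^u$ generate $\Omega^1_Z$, so the zero scheme of $\alpha$ is finite and reduced. By the Gauss--Bonnet formula, it consists of $|e(Z)|$ points. It is nonempty by Proposition \ref{prop:notbig}, and hence $e(Z)\neq0$.

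Let $\pi\colon X'\to X$ be the blow-up of these points, with exceptional divisor $E$. (If $d=1$, then $\pi$ is the identity and $E$ is the sum of the points.) At each zero the coefficients of $\alpha$ generate the maximal ideal. Therefore $\pi^*\alpha$ is a nowhere vanishing section of
\begin{equation*}
\mE=\big(\pi^*\Omega^1_X(\log D)\big)(-E)\subseteq\Omega^1_{X'}(\log \pi^{-1}D) \ .
\end{equation*}
By Proposition \ref{prop:notbig}, the divisor $\pi^*L-dE$ is not big.

Suppose that a nonzero section of $mL$ vanishes to order at least $md+1$ at every zero of $\alpha$. Then $m\pi^*L-(md+1)E$ is linearly equivalent to an effective divisor, so
\begin{equation*}
(md+1)(\pi^*L-dE)=\pi^*L+d\big(m\pi^*L-(md+1)E\big)
\end{equation*}
is big, which we have just excluded. Thus a section of $mL$ is determined by its jets of order $md$ at the $|e(Z)|$ zeros of $\alpha$. The space of such jets at one point has dimension $\binom{md+d}{d}$.
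\end{proof}

\section{Convex cells in tropicalizations}
\label{sec:cells}

From now on $Z$ may be singular, but its stabilizer is finite. We set $n=d+1$. By a \emph{monomial} we mean a function $x^ut^k$ with $(u,k)\in M\oplus\Z$. Monomials are units on $\mZ$, and a valuation $v$ of $\C(\mZ)$ defines a vector $\nu(v)\in N_\R\times\R$ through its values on them.

We first construct the log canonical model. Choose a closed embedding $T\subseteq\mathbb A^r$, and let $\overline\mZ$ be the closure of $\mZ$ in $\mathbb P^r\times B$. Its boundary $\overline\mZ\setminus\mZ$ is the support of an ample effective Cartier divisor $H_0$, namely the sum of the hyperplane at infinity and $\dv(t)$. By a sequence of blow-ups we obtain an snc model $\pi\colon X\to\overline\mZ$ whose exceptional locus is a divisor that is snc together with $D$. Choose an effective exceptional divisor $F_0$ such that $-F_0$ is $\pi$-ample. For $k\gg0$, the divisor $H=k\pi^*H_0-F_0$ satisfies:
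\begin{equation}
\label{eq:H}
\begin{gathered}
\text{$H$ is ample and has snc support, and its coefficients are}\\
\text{positive on all components of $D$ and nonpositive elsewhere.}
\end{gathered}
\end{equation}

For small rational $\varepsilon>0$ and a general effective $H'\sim_\Q H$, the pair $(X,D-\varepsilon H+\varepsilon H')$ is Kawamata log terminal. Its log canonical divisor is $\Q$-linearly equivalent to $K_X+D$, which is big over $B$. By \cite[Thm.\ 1.2]{BCHM}, the log canonical model
\begin{equation*}
Y=\Proj\bigoplus_{m\geq0}H^0\big(X,m(K_X+D)\big)
\end{equation*}
exists. This means the following. The variety $Y$ is normal and projective over $B$, the map $X\dashrightarrow Y$ is birational, and every prime divisor of $Y$ is the transform of one of $X$. If $\Delta$ is the transform of $D$, then $L=K_Y+\Delta$ is $\Q$-Cartier and ample. Finally, on a common resolution $p\colon W\to X$, $q\colon W\to Y$, the divisor $p^*(K_X+D)-q^*L$ is effective and $q$-exceptional.

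It follows that $(Y,\Delta)$ is log canonical, that its lc places are lc places of $(X,D)$, and that $H^0(Y,mL)=H^0(X,m(K_X+D))$ for all $m\geq 0$. Hence
\begin{equation}
\label{eq:rank}
\dim_\C H^0(Y,mL)/tH^0(Y,mL)=P_m(Z) \ .
\end{equation}
The divisor of a monomial on $Y$ is supported on $\Delta$. We always take $W$ projective over $B$ and such that the exceptional loci of $p$ and $q$ together with $p^{-1}(\Supp H)$ form an snc divisor $\Sigma$. The divisor $\Xi$ of \eqref{eq:crepant} is supported on $\Sigma$.

\begin{defn}
A point $y\in Y$ is a \emph{corner} if it is the center of a valuation that induces a generic point of $\Trop(Z)$.
\end{defn}

If $Z$ is a smooth curve with stable reduction over $B$, the corners are the nodes and marked points of the stable fiber. The next proposition shows that they behave similarly in general.

\begin{prop}
\label{prop:corner}
Let $v$ induce a generic point of $\Trop(Z)$, and let $y$ be its center on $Y$. Let $f_1,\dots,f_n$ be monomials whose values under $v$ are rationally independent. Then $y$ is a closed point over $o$, it is an lc center of $(Y,\Delta)$, and the form $\eta=\dlog f_1\wedge\dots\wedge\dlog f_n$ generates $\mO_Y(L)$ near $y$. In particular, there are finitely many corners, and $L$ is Cartier near each of them.
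\end{prop}

\begin{proof}
Let $z_1,\dots,z_k$ be local equations of the components of $\Sigma$ through the center $\tilde y$ of $v$ on $W$. In the local ring at $\tilde y$ we have
\begin{equation}
\label{eq:monomial}
f_i=(\text{unit})\cdot\prod_j z_j^{a_{ij}} \ .
\end{equation}
As the numbers $v(f_i)$ are independent, we must have $k=n$ and $\det(a_{ij})\neq0$. So $\tilde y$ and $y=q(\tilde y)$ are closed points, and they lie over $o$ because $v(t)>0$. Moreover, $\eta$ is a unit multiple of $\dlog z_1\wedge\dots\wedge\dlog z_n$ at $\tilde y$.

The form $\eta$ is a section of $K_X+D$, so the $\Q$-Cartier divisor $G=\dv_Y(\eta)+\Delta$ is effective. Its pull-back is $q^*G=\dv_W(\eta)+\Xi$. Near $\tilde y$ this divisor is supported on $\Sigma$, with coefficients $\xi_F-1\leq0$. Being effective, it vanishes near $\tilde y$. Thus $y\notin\Supp G$, and all $n$ components of $\Sigma$ through $\tilde y$ have coefficient $1$ in $\Xi$. Blowing up $\tilde y$ gives an lc place with center $y$.
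\end{proof}

We now show that $Y$ is formally toric at a corner. This is close to the characterization of toric singularities by Moraga and Svaldi \cite{MS21}. In our situation there is a direct proof, which recovers the torus action from logarithmic vector fields as in the work of Winkelmann \cite{Win04}.

\begin{prop}
\label{prop:toric}
Let $y$ be a corner, and let $R=\mO_{Y,y}$. There are a lattice $\Lambda$ of rank $n$, a strongly convex rational $n$-dimensional cone $\sigma$ in its dual, and an isomorphism $\widehat R\cong\C[[\sigma^\vee\cap\Lambda]]$ under which $\Delta$ corresponds to the toric boundary. Every monomial is a unit times a character, and the resulting homomorphism $\lambda\colon M\oplus\Z\to\Lambda$ has finite cokernel.
\end{prop}

\begin{proof}
We keep the notation of the previous proof. The $f_i$ form a transcendence basis of $\C(Y)$. Let $\theta_1,\dots,\theta_n$ be the derivations of $\C(Y)$ dual to the forms $\dlog f_i$. Since $\eta$ generates $K_Y+\Delta$ near $y$, these forms are a basis of $\Omega^1_Y(\log\Delta)$ at the generic point of every prime divisor through $y$. So the $\theta_i$ preserve the local ring of each such divisor, and also its maximal ideal if the divisor belongs to $\Delta$. As $R$ is normal, they preserve $R$ and the ideal $I\subseteq R$ of $\Delta$.

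The units of $\widehat\mO_{W,\tilde y}=\C[[z_1,\dots,z_n]]$ form a divisible group. After multiplying the $z_j$ by units, we may thus assume that the units in \eqref{eq:monomial} are all equal to $1$. The derivation $z_j\partial/\partial z_j$ then restricts to $\sum_ia_{ij}\theta_i$ on $\C(Y)$, because the two agree on $f_1,\dots,f_n$. Hence it preserves $R$ and $I$.

The ring $\widehat R$ is a normal domain. Zariski's subspace theorem \cite[\S10]{Abh98} says that if the local ring of a variety at a closed point is analytically irreducible and is birationally dominated by another such local ring, then it carries the subspace topology. So $\widehat R$ and $I\widehat R$ are the closures of $R$ and $I$ in $\C[[z_1,\dots,z_n]]$, and they too are stable under all $z_j\partial/\partial z_j$.

A closed subspace with this stability property contains every term $c_bz^b$ of each of its elements. Indeed, modulo any given power of the maximal ideal, the projection onto that term is a polynomial in the operators $z_j\partial/\partial z_j$. It follows that $\widehat R=\C[[\Gamma]]$ for a submonoid $\Gamma\subseteq\Z^n_{\geq0}$, and that $I\widehat R$ is generated by characters. The monoid $\Gamma$ is finitely generated because $\widehat R$ is noetherian. It is saturated in the group $\Lambda$ that it generates because $\widehat R$ is normal, and $\Lambda$ has rank $\dim \widehat R=n$. So $\Gamma=\sigma^\vee\cap\Lambda$ for a cone $\sigma$ as in the statement, and $\Delta$ is contained in the toric boundary.

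The divisor of a monomial $f$ on $\Spec\widehat R$ is therefore torus-invariant, so the fractional ideal $f\widehat R$ is generated by characters. By Nakayama's lemma it is generated by one of them. This defines $\lambda$. The vectors $\lambda(f_i)=(a_{i1},\dots,a_{in})$ are independent, so the cokernel of $\lambda$ is finite. Consequently some $f_i$ has a zero or pole along any given toric boundary divisor, and that divisor belongs to $\Delta$.
\end{proof}

The dual of $\lambda$ is injective, so it identifies $\sigma$ with an $n$-dimensional cone $\sigma_y\subseteq N_\R\times\R$. Since $t$ vanishes at $y$, the last coordinate is nonnegative on $\sigma_y$ and positive on its relative interior.

\begin{defn}
The \emph{cell} of a corner $y$ is the $d$-dimensional rational polyhedron
\begin{equation*}
Q_y=\{w\in N_\R\mid (w,1)\in\sigma_y\} \ .
\end{equation*}
We denote the set of all cells by $\mP$.
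\end{defn}

\begin{prop}
\label{prop:cover}
The union of the cells is $\Trop(Z)$. The number $f^j$ of distinct faces of codimension $j$ of cells is at most the number of $j$-dimensional lc centers of $(Y,\Delta)$ contained in the fiber over $o$.
\end{prop}

\begin{proof}
A point $w$ in the relative interior of $Q_y$ gives an interior point of $\sigma$, and hence a monomial valuation $v$ on $\C[[\sigma^\vee\cap\Lambda]]$. Its restriction to $\C(Y)$ satisfies $\nu(v)=(w,1)$ and extends the valuation of $\C(B)$. So $w\in\Trop(Z)$, and $Q_y\subseteq\Trop(Z)$ because the tropicalization is closed.

Conversely, let $v$ induce a generic point $w$, and let $y$ be its center. A monomial whose exponent is nonnegative on $\sigma_y$ lies in $\widehat R\cap\C(Y)=R$, so $v$ is nonnegative on it. This shows $(w,1)=\nu(v)\in\sigma_y$. Generic points are dense and there are finitely many cells, so the cells cover $\Trop(Z)$.

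By Proposition \ref{prop:toric}, the rays of $\sigma_y$ correspond bijectively to the formal branches at $y$ of the components $\Delta_i$ of $\Delta$. The ray of any branch of $\Delta_i$ is spanned by $\nu_i=\nu(\ord_{\Delta_i})$. So each component through $y$ has exactly one branch there.

A face of $Q_y$ of codimension $j$ is the slice of a face $\tau$ of $\sigma_y$ of codimension $j$ on which the last coordinate is not identically zero. Consider the intersection of those $\Delta_i$ through $y$ with $\nu_i\in\tau$. Formally at $y$, it is the orbit closure of $\tau$. It therefore has a unique irreducible component $V$ through $y$, of dimension $j$. This $V$ is an lc center and lies over $o$, and the only components of $\Delta$ containing it are those we have intersected. Thus $\tau$ is the cone spanned by $\{\nu_i\mid V\subseteq\Delta_i\}$, so the face is determined by $V$.
\end{proof}

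It remains to count lc centers. When $L$ is Cartier, the following statement is a case of the Ambro--Fujino vanishing theorem \cite{Fuj11}. We need it without that assumption, and \eqref{eq:H} allows us to deduce it from (V1).

\begin{prop}
\label{prop:vanishing}
Let $S$ be a possibly empty union of lc centers of $(Y,\Delta)$, with its reduced structure, and assume that $L$ is Cartier near $S$. Then
\begin{equation*}
H^i\big(Y,\mI_S\cdot\mO_Y(mL)\big)=0\qquad\text{for all } i>0 \text{ and } m\geq2\ .
\end{equation*}
\end{prop}

\begin{proof}
Choose an effective Cartier divisor $G$ on $Y$ that contains $S$, and contains no lc center other than those in $S$. Choose $W$ such that $\Sigma+q^*G$ has snc support and every lc center is the image of an lc place on $W$. For rational numbers $0<\varepsilon\ll\delta\ll1$ put
\begin{equation*}
\Theta=\delta q^*G-\varepsilon p^*H=\sum_F\vartheta_FF \ .
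\end{equation*}
The divisor $A=(m-1)q^*L-\Theta=q^*\big((m-1)L-\delta G\big)+\varepsilon p^*H$ is nef and big, both over $B$ and over $Y$. Set
\begin{equation*}
\mM=\mO_W(K_W+\lceil A\rceil)=\mO_W\big(\lceil mq^*L-\Xi-\Theta\rceil\big) \ .
\end{equation*}
Since $B$ is affine, (V1) and the Leray spectral sequence give $H^i(Y,q_*\mM)=0$ for $i>0$. We claim that $q_*\mM=\mI_S\cdot\mO_Y(mL)$.

For a nonzero rational function $g$, let $n_F$ be the coefficient of $F$ in $\dv_W(g)+mq^*L$. Then $g$ is a section of $q_*\mM$ over an open set if and only if
\begin{equation}
\label{eq:condition}
n_F>\xi_F+\vartheta_F-1
\end{equation}
for all prime divisors $F$ over that set.

Suppose that $F$ is not $q$-exceptional. Then $n_F$ is an integer and $\xi_F\in\{0,1\}$. If $\xi_F=0$, then $F$ is the transform of a divisor of $X$ outside $D$, so $\vartheta_F\geq0$ by \eqref{eq:H}. In both cases \eqref{eq:condition} forces $n_F\geq0$. Hence $q_*\mM\subseteq\mO_Y(mL)$.

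Now let $g$ be a section of $\mO_Y(mL)$, so that $n_F\geq0$ for every $F$. As $\Theta$ is small, \eqref{eq:condition} holds whenever $\xi_F<1$. If $\xi_F=1$, then $p(F)$ is a stratum of $D$. It lies in no other component of the snc divisor $\Supp H$, so $F$ has positive coefficient in $p^*H$. If moreover $q(F)\not\subseteq S$, then $\vartheta_F<0$, and again \eqref{eq:condition} holds. If instead $q(F)\subseteq S$, then $0<\vartheta_F<1$, and $n_F$ is an integer because $L$ is Cartier near $S$. In this case \eqref{eq:condition} says exactly that the section vanishes on $q(F)$. These sets $q(F)$ cover $S$, which proves the claim.
\end{proof}

Part (i) of Theorem \ref{thm:main} is now immediate.

\begin{cor}
\label{cor:facets}
There are at most $P_2(Z)$ corners. In particular, $|\mP|\leq P_2(Z)$.
\end{cor}

\begin{proof}
Let $S$ be the set of corners. By Propositions \ref{prop:corner} and \ref{prop:vanishing}, evaluation gives a surjection $H^0(Y,2L)\to\C^S$. It vanishes on $tH^0(Y,2L)$, so the bound follows from \eqref{eq:rank}.
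\end{proof}

The next proposition is part (ii). Together with Corollary \ref{cor:facets} and Proposition \ref{prop:plurigenera} it completes the proof of the theorem.

\begin{prop}
Let $Z$ be schön, and set $F_j=\sum_{i=0}^j(-1)^{j-i}\binom jiP_{i+2}(Z)$. Then we have $f^j\leq F_j\leq P_{j+2}(Z)$.
\end{prop}

\begin{proof}
The log canonical model can be computed from an snc model on which $K_X+D$ is globally generated. So $L$ is Cartier and globally generated. Let $Y_o$ be the scheme-theoretic fiber over $o$, let $S$ be the union of the $j$-dimensional lc centers contained in it, and put $\mG=\mI_S/t\mO_Y$.

Proposition \ref{prop:vanishing}, applied to $S$ and to the empty set, shows that $\mG(mL)$ and $\mO_{Y_o}(mL)$ have no higher cohomology for $m\geq2$. With \eqref{eq:rank} it also shows that $h^0(Y_o,mL)=P_m(Z)$. Therefore
\begin{equation*}
P_m(Z)=\chi\big(\mO_S(mL)\big)+\chi\big(\mG(mL)\big)\qquad\text{for } m\geq 2\ .
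\end{equation*}
We take the $j$-th forward difference of both sides at $m=2$. On the left we get $F_j$. The first term on the right gives the degree $L^j\cdot S$. This is at least the number of components of $S$, and hence at least $f^j$ by Proposition \ref{prop:cover}.

For the second term, let $\mG_0=\mG$ and define $\mG_k$ inductively by an exact sequence
\begin{equation*}
0\to\mG_{k-1}(-L)\to\mG_{k-1}\to\mG_k\to0 \ ,
\end{equation*}
using a section of $L$ that vanishes at no associated point of $\mG_{k-1}$. By induction, $\mG_k(mL)$ has no higher cohomology for $m\geq k+2$. The second term thus gives
\begin{equation*}
\chi\big(\mG_j((j+2)L)\big)=h^0\big(\mG_j((j+2)L)\big)\geq0 \ .
\end{equation*}
This proves $f^j\leq F_j$. In particular all $F_i$ are nonnegative, and $P_{j+2}(Z)=\sum_i\binom jiF_i\geq F_j$.
\end{proof}

\begin{rem}
\label{rem:puiseux}
The bound $\binom{3d}d|e(Z)|$ also holds for smooth $Z$ with $e(Z)\neq0$ over the full field of Puiseux series. To see this, fix the supports of a system of equations for $Z$. It is a constructible condition on the coefficients that they define a smooth variety of dimension $d$ and Euler characteristic $e(Z)$. It is a first-order condition in the language of valued fields, with parameter $t$, that the tropicalization is the given rational polyhedral set. By Robinson's model completeness theorem for algebraically closed valued fields \cite{Rob56}, both conditions can be met with coefficients in $K$.
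\end{rem}

Although part (iii) of the theorem concerns smooth varieties, it says something about every hypersurface, because the complement of a hypersurface is smooth. The number $|e(V(f))|$ below is the degree of the toric polar map of $f$ \cite{Huh13,FMS22}.

\begin{cor}
Let $f$ be a Laurent polynomial over $K$ in $n\geq 1$ variables whose Newton polytope has dimension $n$. Then the subdivision of the Newton polytope induced by the valuations of the coefficients has at most $\binom{3n}n|e(V(f))|$ vertices. In particular, so does the Newton polytope itself.
\end{cor}

\begin{proof}
The graph $Z=\{z=f\}\subseteq \G_m^n\times\G_m$ is isomorphic to $\G_m^n\setminus V(f)$. It is thus smooth of dimension $n$, with $e(Z)=-e(V(f))$. Its stabilizer is finite, since the Newton polytope of $z-f$ has dimension $n+1$. The set $\Trop(Z)$ contains the graph of the tropical polynomial of $f$. This graph has one $n$-dimensional linear piece for each vertex of the subdivision, and these pieces have distinct affine spans. Each of these spans must be the span of a cell, so Theorem \ref{thm:main} gives the result.
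\end{proof}

We finish by testing the bounds on examples.

\begin{example}
\label{ex:hypersurface}
Let $Z$ be a hypersurface whose coefficients induce a unimodular triangulation of its $(d+1)$-dimensional Newton polytope $\Pi$. It is schön, and on its closure in a suitable smooth toric variety the divisor $K_X+D$ is the restriction of the toric divisor of $\Pi$. Let $s_k$ be the number of $k$-simplices of the triangulation. For $m\geq1$ we have $|m\Pi\cap M|=\sum_ks_k\binom{m-1}k$, so for $m\geq2$ the restriction sequence gives
\begin{equation*}
P_m(Z)=|m\Pi\cap M|-|(m-1)\Pi\cap M|=\sum_{j\geq0}s_{j+1}\binom{m-2}j \ .
\end{equation*}
Hence $F_j=s_{j+1}$, which is the number of faces of codimension $j$ in the tropical hypersurface.

No covering by $d$-dimensional convex polyhedra does better. The three facets at a face of codimension one have distinct affine spans, so every such polyhedron lies in a single facet. Each face of the hypersurface then contains a face of the same dimension of one of the polyhedra. So the bound in part (i) and the first bound in part (ii) are sharp for all $d$ and $j$.
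\end{example}

\begin{example}
For a smooth curve of genus $g$ with $r$ punctures and $e(Z)<0$, Riemann--Roch gives $P_2(Z)=3g-3+2r$. For the complement of $r\geq d+2$ hyperplanes in general position in $\mathbb P^d$, the divisor $K_X+D$ has degree $r-d-1$, so $P_2(Z)=\binom{2r-d-2}d$. These are the two numbers from the introduction.
\end{example}

\begin{example}
\label{ex:pants}
Let $Z\subseteq\G_m^{2d}$ be the product of $d$ copies of the line $\{x_1+x_2=1\}$. Then $|e(Z)|=1$, and $\Trop(Z)$ consists of $3^d$ cones with distinct linear spans. So the constant $\binom{3d}d$ is optimal for $d=1$, and in general it cannot be lowered below $3^d$. We do not know whether $3^d$ is the optimal constant.
\end{example}

\end{document}
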